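\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remarks}[equation]{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\GKdim}{\operatorname{GKdim}}

\begin{document}
\title[Simple augmentation ideals]{Simple augmentation ideals, Ore group algebras and the Dixmier-Moeglin Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite finitely generated group $G$ such that, for every field $k$, the group algebra $kG$ is an Ore domain whose only proper nonzero ideal is the augmentation ideal. More generally, we determine the ideals of $RG$ for every ring $R$. Thus $kG$ is Goldie, has the ascending chain condition on ideals and satisfies the Dixmier-Moeglin Equivalence, although $G$ is not polycyclic-by-finite. The algebra $kG$ is not one-sided noetherian.
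\end{abstract}
\maketitle

\section{Introduction}\label{intro}

We study three questions about group algebras by means of a single example.

The first asks which group algebras are noetherian. Those of polycyclic-by-finite groups are, by Hall's theorem \cite{H}, and the converse is a long-standing problem; see \cite{AHV,BBS}. Bell, Brown and Stafford \cite{BBS} analyse a minimal counterexample $\widehat G$ of finite Krull dimension. Over an algebraically closed field $k$ of characteristic $0$, they show that $\widehat G$ is finitely generated, amenable, and either simple or hereditarily just infinite. If the Krull dimension is one and $k$ is uncountable, they show that the augmentation ideal is the only proper nonzero ideal of the prime Goldie ring $k\widehat G$ \cite[\S4]{BBS}. One would like to know whether this description is already contradictory.

That leads to the second question, which goes back to Kaplansky: for which groups is the augmentation ideal the only proper nonzero ideal? Such a group is simple, but simplicity is far from sufficient. If two nontrivial elements $g,h$ of a permutation group have disjoint supports, then $(1-g)(1-h)$ annihilates the permutation module. This rules out Thompson's simple groups and the simple amenable groups of Juschenko and Monod \cite{JM}. Bonvallet, Hartley, Passman and Smith \cite{BHPS} proved that algebraically closed groups and universal locally finite groups do have the property, and many more locally finite examples are known \cite{Z}. None of these groups is finitely generated. We know of no earlier infinite finitely generated example, amenable or not, over any field.

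Write $\omega(G)$ for the augmentation ideal of $\Z G$. Our main result is proved in \S\ref{limit}.

\begin{theorem}\label{main}
There is an infinite finitely generated group $G$ with the following properties.
\begin{enumerate}
\item[(i)] For every ring $R$, the ideals of $RG$ are precisely the sets $\mathfrak a\oplus\mathfrak b\,\omega(G)$, where $\mathfrak a\subseteq\mathfrak b$ are ideals of $R$. In particular, for every field $k$, the only proper nonzero ideal of $kG$ is the augmentation ideal.
\item[(ii)] For every field $k$, the algebra $kG$ is an Ore domain.
\end{enumerate}
\end{theorem}

Thus the two-sided Hilbert Basis Theorem holds for $G$: if $R$ has the ascending chain condition (ACC) on ideals, then so does $RG$.

The third question concerns the Dixmier-Moeglin Equivalence (DME), the assertion that the primitive, rational and locally closed prime ideals of an algebra coincide. Brown and Stafford conjectured that, over an algebraically closed field of characteristic $0$, a noetherian pointed Hopf algebra satisfies the DME if and only if it has finite Gelfand-Kirillov dimension, if and only if its group of group-likes is nilpotent-by-finite. This is proved for group algebras of polycyclic-by-finite groups in \cite[Theorem~1.2]{BBS}. It fails if the noetherian hypothesis is replaced by the Goldie conditions together with ACC on ideals.

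\begin{corollary}\label{DME}
Let $G$ be as in Theorem~\ref{main} and let $k$ be any field. Then $kG$ is an affine pointed Hopf algebra and a primitive Goldie domain with ACC on ideals. It satisfies the DME, but $G$ is not polycyclic-by-finite and $\GKdim kG=\infty$.
\end{corollary}

We do not settle the converse of Hall's theorem or the Brown-Stafford conjecture, since our algebra is not one-sided noetherian (Remarks~\ref{final}). The example shows that neither can be deduced from the Goldie conditions and the lattice of two-sided ideals alone.

The group $G$ is a direct limit of finitely presented covers of wreath products $C\wr_YP$, where $C$ and $P$ are perfect, torsion-free and abelian-by-finite. In \S\ref{ideals} we give a condition forcing an ideal of the group ring of such a wreath product to contain the augmentation ideal of the base group. In \S\S\ref{tf}--\ref{top} we map each cover onto a new wreath product that is normally generated by the old base group. Alternating these two steps gives the theorem.

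Several of the ideas have antecedents. Shortening supports by commutator operators is the method of \cite{BHPS}. The covers of wreath products occur in \cite{Co}. Section~\ref{tf} refines the factorisation results of Linnell and Schick \cite{LS} and Schreve \cite{Sc}, and the induction in Corollary~\ref{FP} follows Schreve's. The surgery in \S\ref{bundles} is modelled on the retractions of Haglund and Wise \cite{HW} and on Wilton's alternating quotients \cite{W}. Retaining F{\o}lner sets along a direct limit is a standard device.

\subsection{Notation}\label{notation}
Rings have an identity. Groups act on the right, $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. The stabiliser of a point $z$ in a group $K$ is $K_z$. A homomorphism $\beta$ \emph{dominates} $\phi$ if $\ker\beta\subseteq\ker\phi$.

A \emph{lattice} in a finitely generated abelian-by-finite group is a normal free abelian subgroup $A$ of finite index; $A^m$ is its subgroup of $m$th powers. A \emph{Bieberbach group} is a torsion-free finitely generated abelian-by-finite group. The Hirsch number is denoted by $h(-)$. In a Bieberbach group, finite unions of cosets of subgroups are closed in the profinite topology.

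\emph{Throughout, $C$ is a fixed perfect Bieberbach group with a lattice $A_C$ such that $C/A_C\cong\Alt(5)$.} To obtain one, write $\Alt(5)=\mathbb F/N$ with $\mathbb F$ free of finite rank. Then $E=\mathbb F/N'$ is torsion-free \cite{Hi}, with lattice $A=N/N'$. Put $C=E'$, so that $E=CA$. Since $\omega(\Alt(5))$ is idempotent, $[A,C]=[A,C,C]\subseteq C'$. Hence $C=C'[A,C]=C'$.

The centre of $C$ is trivial, since the transfer $C\to A_C$ is trivial. For $m\neq0$ the group $C/[A_C^m,C]$ is perfect and centre-by-finite, so it is finite by Schur's theorem.

\section{Ideals in group rings of wreath products}\label{ideals}

Let $\Gamma$ be a group. An \emph{operator} on $\Z\Gamma$ is a $\Z$-linear combination of maps $w\mapsto uwv$ with $u,v\in\Gamma$. For a finite subset $\Sigma$ of $\Gamma$, put
\[
J(\Sigma)=\{\xi(1):\ \xi\text{ an operator with }\xi(g)=0\text{ for all }g\in\Sigma\}.
\]
This is an ideal of $\Z\Gamma$. A homomorphism $\phi$ maps $J(\Sigma)$ into $J(\phi(\Sigma))$. Moreover, a statement $1-g\in J(\Sigma)$ is always a consequence of finitely many relations of $\Gamma$.

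\begin{lemma}\label{criterion}
Suppose that $\omega(\Gamma)\subseteq J(\Sigma)$ for every finite $\Sigma\subseteq\Gamma\setminus\{1\}$. Then the ideals of $R\Gamma$ are as described in Theorem~\ref{main}(i).
\end{lemma}

\begin{proof}
The listed sets are ideals. Let $I$ be any ideal, and let $\mathfrak b$ be the ideal of $R$ formed by the coefficients of $1$ in elements of $I$. Then $I\subseteq\mathfrak b\Gamma=\mathfrak b\oplus\mathfrak b\,\omega(\Gamma)$. Operators extend to $R\Gamma$ and preserve $I$. So if $r+\sum_{g\in\Sigma}r_gg\in I$ with $1\notin\Sigma$, then $rJ(\Sigma)\subseteq I$. Hence $\mathfrak b\,\omega(\Gamma)\subseteq I$, and $I=(I\cap R)\oplus\mathfrak b\,\omega(\Gamma)$.
\end{proof}

For a subgroup $H$ of a group $P$, let $Y=H\backslash P$ and set
\[
\Lambda(P,H)=C\wr_YP=\Big(\bigoplus_{y\in Y}C^{(y)}\Big)\rtimes P .
\]
Here $c^{(y)}$ denotes the copy of $c\in C$ at $y$, and $p^{-1}c^{(y)}p=c^{(yp)}$. We identify $C$ with its copy at the coset $H$.

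\begin{proposition}\label{ring}
Let $P$ be a Bieberbach group and $\Sigma=\{g_1,\dots,g_n\}\subseteq\Lambda(P,H)$. Let $p_i$ be the image of $g_i$ in $P$. Suppose that some $y\in Y$ has an infinite orbit under each $\langle p_i\rangle$. Then $\omega(C)\subseteq J(\Sigma)$.
\end{proposition}

\begin{proof}
We may assume that $n\geq1$. Let $A$ be a lattice of $P$, and choose $m\geq1$ with $t_i=p_i^m\in A$ for all $i$. In the permutation module $\Z Y$ put
\[
e=y\prod_j(1-t_j),\qquad e_i=y\Big(\prod_{j\neq i}(1-t_j)\Big)(1+p_i+\dots+p_i^{m-1}).
\]
Then $e=e_i(1-p_i)$ for each $i$. Write $g_i=b_ip_i$ with $b_i$ in the base group. Since $yA$ is infinite, we may replace $y$ by another point of $yA$ so that the support of each $e_i$ misses that of $b_i$.

Each $t_i$ has infinite order in $A/A_y$, so some homomorphism $A/A_y\to\mathbb R$ vanishes on no $t_i$. It takes its largest value on exactly one term in the expansion of $e$. Hence $e$ has coefficient $\pm1$ at some point $y_*$.

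For $c\in C$ and $f\in\Z Y$, let $c[f]=\prod_x(c^{f(x)})^{(x)}$. For fixed $c$ these elements form an abelian group, and $c[e_i]^{g_i}=c[e_ip_i]$. The operators
\[
\xi_i(w)=w-c[e_i]\,w\,c[e_ip_i]^{-1}
\]
therefore commute with one another, and $\xi_i(g_i)=0$. On the group ring of this abelian group, each $\xi_i$ is multiplication by $1-c[e]$. Applying $\xi_1\cdots\xi_n$ gives
\begin{equation}\label{unip}
(1-c[e])^n\in J(\Sigma)\qquad\text{for all }c\in C.
\end{equation}

Let $B$ be the product of the $C^{(x)}$ over the support of $e$, and let $\mathcal R=\Z B/(J(\Sigma)\cap\Z B)$. The elements of $\prod_xA_C^{(x)}$ that are unipotent in $\mathcal R$ form a normal subgroup $U$ of $B$. By \eqref{unip}, $a[e]\in U$ for $a\in A_C$. Taking commutators with $C^{(x)}$ shows that $U$ contains the copy of $[A_C^{e(x)},C]$ at $x$. So $U$ has finite index in $B$. As $U$ is a finitely generated abelian group of unipotent elements, $\mathcal R$ is a finitely generated $\Z$-module.

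Let $V$ be a simple $\mathcal R$-module. It is finite, of prime characteristic $\ell$, say. Let $\overline C$ be the image of $C^{(y_*)}$ in $\operatorname{GL}(V)$. By \eqref{unip}, $c[e]$ has $\ell$-power order on $V$. Since $c[e]$ is the product of $(c^{(y_*)})^{\pm1}$ and an element centralising $C^{(y_*)}$, some $\ell$-power of each element of $\overline C$ is central in $\overline C$. Thus $\overline C$ is nilpotent. It is also perfect, so it is trivial.

Hence $\omega(C^{(y_*)})$ generates an ideal inside the Jacobson radical of $\mathcal R$. This ideal is idempotent because $C$ is perfect, so it is zero by Nakayama's Lemma. Conjugating by $P$ completes the proof.
\end{proof}

\begin{lemma}\label{normal}
Suppose that $P$ acts faithfully on $Y$. Let $N$ be the normal closure of an element $g\neq1$ of $\Lambda(P,H)$. Then $N\cap C\neq1$. If $g$ is not in the base group, then $N$ contains the base group.
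\end{lemma}

\begin{proof}
If $g$ moves a point $y$, then $[[c,g],c']=[c^{-1},c']$ for $c,c'\in C^{(y)}$. So $N$ contains $C^{(y)}$ and all its conjugates. Otherwise $g$ lies in the base group and has a nontrivial coordinate at some $y$. Since $C$ has trivial centre, $1\neq[g,C^{(y)}]\subseteq C^{(y)}$.
\end{proof}

\section{Torsion-free quotients}\label{tf}

Let $P$ be a finitely generated group, $H$ a subgroup, and $F=F^{-1}$ a finite subset of $P\setminus H$. Put $F_1=F\cup\{1\}$ and define
\[
\Pi=\Pi(P,H,F)=\big\langle\,P*C\ \big|\ [H,C]=1,\ [C,C^f]=1\ (f\in F)\,\big\rangle .
\]
The direct limit of these groups, as $F$ grows, is $\Lambda(P,H)$. Killing $C$ gives a retraction $\Pi\to P$. We shall constantly use the subgroups
\[
L=\langle H,\ C^f\ (f\in F)\rangle\qquad\text{and}\qquad S=CL.
\]
Note that $L$ centralises $C$. Our aim in this section is to find quotients of $\Pi$ that are Bieberbach groups.

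\begin{lemma}\label{thicken}
Let $K$ be a torsion-free subgroup of a finitely generated abelian-by-finite group. Then $AK$ is torsion-free for some lattice $A$.
\end{lemma}

\begin{proof}
Take any lattice $A_0$. By Maschke's Theorem there is a $K$-invariant subgroup $T\subseteq A_0$ such that $T\cap K=1$ and $T(K\cap A_0)$ has finite index. Then $T\rtimes K$ is torsion-free of finite index, and any lattice contained in it will do.
\end{proof}

\begin{definition}\label{pieces}
A subgroup $\Gamma$ of finite index in $\Pi$ is \emph{clean} if $\Gamma\cap SFS=\emptyset$. In this case let $X=\Gamma\backslash\Pi$ and let $w\subseteq X$ be the $S$-orbit of the coset $\Gamma$, so that $wF\cap w=\emptyset$.

For $x\in w$, let $K(x)$ be the subgroup of $\Pi_x$ consisting of those elements that can be written as $\kappa_1\cdots\kappa_r$, with $\kappa_i\in P\cup C$, in such a way that $x\kappa_1\cdots\kappa_{i-1}\notin w$ whenever $\kappa_i\notin P$. The \emph{pieces} of $\Gamma$ are $S\cap\Gamma$ and the finitely many groups $K(\Gamma c)$ with $c\in C$.
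\end{definition}

\begin{proposition}\label{unwrap}
Let $\phi:\Pi\to\Phi$ be an epimorphism onto an abelian-by-finite group. Let $\mathcal G$ be a finite set of clean subgroups containing $\ker\phi$. Assume that
\begin{enumerate}
\item[(a)] each element of prime order in $\Phi$ is conjugate into $\phi(\Gamma)$ for some $\Gamma\in\mathcal G$;
\item[(b)] $\phi(K)$ is torsion-free for every piece $K$ of every $\Gamma\in\mathcal G$.
\end{enumerate}
Then $\phi$ factors as $\Pi\twoheadrightarrow E\to\Phi$, where $E$ is a Bieberbach group and $E\to\Phi$ has abelian kernel.
\end{proposition}

\begin{proof}
By Lemma~\ref{thicken} there is a lattice $A$ of $\Phi$, contained in every $\phi(\Gamma)$, such that $A\phi(K)$ is torsion-free for every piece $K$. Let $M=\phi^{-1}(A)$, let $M^\#/M'$ be the torsion subgroup of $M/M'$, and put $E=\Pi/M^\#$. Then $M^\#\subseteq\ker\phi\subseteq M$, and we need only show that $E$ is torsion-free.

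Suppose that $\gamma\in\Pi$ has prime order $\ell$ modulo $M^\#$. Then $\gamma\notin M$, so $\phi(\gamma)$ has order $\ell$. By (a) we may assume that $\gamma\in\Gamma\in\mathcal G$. Put $Q=\Pi/M$ and let $U$ be the image of $\Gamma S$ in $Q$. Thus $UF\cap U=\emptyset$.

Call a \emph{region} a class of the equivalence relation on $Q$ generated by $x\sim xp$ for $p\in P$, and by $x\sim xc$ for $c\in C$ and $x\notin U$. Write $\reg(x)$ for the region of $x$. Every region meets $U$, since otherwise it would be $\Pi$-invariant. Each $L$-orbit in $U$ lies in a single region, since $UF\cap U=\emptyset$.

Form a bipartite graph $\mathcal T$ whose vertices are the regions and the $S$-orbits in $U$. Its edges are the $L$-orbits $xL\subseteq U$, directed from $\reg(x)$ to $xS$. The group $\Gamma/M$ acts on $\mathcal T$ by left multiplication. Define $1$-chains of $\mathcal T$ by
\[
b(x,p)=0,\qquad b(x,c)=\begin{cases}xL-xcL&\text{if }x\in U,\\0&\text{otherwise,}\end{cases}
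\]
for $x\in Q$, $p\in P$ and $c\in C$. Extend $b$ to $P*C$ by the rule $b(x,gg')=b(x,g)+b(xg,g')$.

We check that $b$ descends to $\Pi$. For $l\in L$ we have $b(xl,c)=b(x,c)$, which deals with the relations $[H,C]=1$. For $l=f^{-1}c'f$ we also have
\[
b(xc,l)=b(xf^{-1}\cdot fcf^{-1},\,c')=b(xf^{-1},c')=b(x,l),
\]
so that $b(x,lc)=b(x,cl)$, as required.

Checking on generators shows that $b$ is $\Gamma$-equivariant and that $\partial b(x,g)=\reg(xg)-\reg(x)$. On $M$, the map $b(1,-)$ is a homomorphism to a free abelian group, so it kills $M^\#$. Hence
\[
0=b(1,\gamma^\ell)=(1+\gamma+\dots+\gamma^{\ell-1})\,b(1,\gamma).
\]
Suppose that $\gamma$ fixes no vertex of $\mathcal T$. Then $\langle\gamma M\rangle$ acts freely on vertices and edges, so $b(1,\gamma)=(\gamma-1)b'$ for some $1$-chain $b'$. It follows that $\reg(1)-\partial b'$ is $\gamma$-invariant. The sum of its coefficients is then divisible by $\ell$, whereas it equals $1$.

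So $\gamma$ fixes a vertex. Every vertex has the form $MgS$ or $\reg(Mgc)$ with $g\in\Gamma$ and $c\in C$. In the first case $\gamma^g\in M(S\cap\Gamma)$. In the second, a chain of elementary equivalences from $Mgc$ to $M\gamma gc$ projects to a loop at $\Gamma c$ in $X$, and so $\gamma^{gc}\in MK(\Gamma c)$. Either way $\phi(\gamma)$ is conjugate into a torsion-free group $A\phi(K)$, a contradiction.
\end{proof}

\begin{corollary}\label{FP}
Let $P$ be a Bieberbach group. Every homomorphism $\theta$ from $\Pi$ to a finite group is dominated by a homomorphism onto a Bieberbach group.
\end{corollary}

\begin{proof}
We first prove the corresponding statement for a graph product $W$ of finitely many copies of $C$, by induction on their number. Removing one vertex gives $W=\Pi(W_1,W_2,\emptyset)$, where $W_2\subseteq W_1$ is generated by its neighbours. There are retractions $\rho_1:W\to W_1$ and $\rho_2:W\to C$. By induction, $\theta|_{W_1}$ is dominated by a map $\beta$ onto a Bieberbach group $B$. Put $\phi=(\theta,\beta\rho_1,\rho_2)$. The subgroup $W$ itself is clean, with pieces $W_1$ and $W_2\times C$. Their images under $\phi$ embed in $B\times C$, so Proposition~\ref{unwrap} applies.

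Now choose a lattice $D\subseteq\ker\theta$ of $P$ with $F\cap HD=\emptyset$. Then $\theta$ factors through $\Pi(P,HD,F)=W\rtimes P$. Here $W$ is the graph product of copies of $C$ over the finite graph with vertex set $HD\backslash P$ and edges $\{HDp,HDfp\}$. By the first paragraph, $W$ has a normal subgroup $N\subseteq\ker\theta$ with $W/N$ a Bieberbach group. Since $D$ centralises $W$, we may replace $N$ by the intersection of its finitely many $P$-conjugates. Then $(W/N)\rtimes P$ is the required quotient.
\end{proof}

\section{Surgery on finite actions}\label{bundles}

The quotients just constructed all dominate the retraction $\Pi\to P$. We need quotients of the opposite kind.

\begin{definition}
A homomorphism $\phi$ defined on $\Pi$ is \emph{full} if $\phi(C)$ normally generates $\phi(\Pi)$. A nontrivial subgroup $H$ of a Bieberbach group is \emph{$n$-small} if it has $n$ conjugates whose intersections with a lattice generate their direct product.
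\end{definition}

Smallness does not depend on the lattice, and it passes to nontrivial subgroups. The $n$ conjugates intersect pairwise trivially. \emph{In this section $P$ is a perfect Bieberbach group with lattice $A$, the subgroup $H$ is $4$-small, and $\Pi=\Pi(P,H,F)$.} In particular $\Pi$ is perfect.

\begin{lemma}\label{goursat}
\begin{enumerate}
\item[(i)] Let $N_1,\dots,N_r$ be normal subgroups of a group, with trivial intersection. Then any epimorphism onto a nonabelian simple group kills some $N_i$.
\item[(ii)] If $\phi_1,\dots,\phi_r$ are full, then so is $(\phi_1,\dots,\phi_r)$. If $\Pi\twoheadrightarrow E\to\Phi$ is full and $E\to\Phi$ has abelian kernel, then $\Pi\to E$ is full.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) failed, the trivial group $[N_1,\dots,N_r]$ would map onto the simple group. A homomorphism defined on $\Pi$ fails to be full exactly when its image has a simple quotient killing $C$. Such a quotient is nonabelian, so (ii) follows from (i).
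\end{proof}

\subsection{Cutting and pasting}
A \emph{bundle} is a finite $\Pi$-set $Z$ with a map $\alpha:Z\times\Pi\to\Pi$ such that $\alpha(z,gg')=\alpha(z,g)\alpha(zg,g')$. Equivalently, it is an action $(x,z)g=(x\alpha(z,g),zg)$ of $\Pi$ on $\Pi\times Z$ that commutes with left multiplication. Each homomorphism $\beta:\Pi\to B$ then gives a homomorphism
\[
\beta_Z:\Pi\to B^Z\rtimes\Sym(Z),\qquad g\mapsto\big((\beta\alpha(z,g))_{z\in Z},\ g|_Z\big).
\]
A subgroup $K$ is \emph{idle} on $U\subseteq Z$ if it acts trivially on $\Pi\times U$. The bundle \emph{displays} $K$ at $z$ if $\alpha(z,g)=g$ for all $g\in K$; in that case $\beta_Z|_K$ dominates $\beta|_K$. Every finite $\Pi$-set carries the \emph{tautological} bundle, given by $\alpha(z,g)=g$.

We use two operations on bundles. Both leave the action of $P$ unchanged.

\emph{Cutting.} Given an $S$-invariant set $U\subseteq Z$, redefine $C$ to be idle on $U$. This again gives a bundle. Indeed, $U'=Z\setminus U$ is $H$-invariant, so the relations $[H,C]=1$ persist. Both $U'$ and $U'f$ are invariant under $C$ and under $C^f$, so the relations $[C,C^f]=1$ persist too.

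\emph{Pasting.} A \emph{port} is an $L$-orbit $W$ on which $C$ is idle and for which $WF\cap W=\emptyset$. Two ports are \emph{isomorphic} if the sets $\Pi\times W$ are isomorphic as $(\Pi,L)$-bisets. This holds if they have base points $z$ with the same stabiliser $L_z$ and the same homomorphism $\alpha(z,-)$ on it.

Let $I$ be a finite transitive $C$-set. Let $(W_i)_{i\in I}$ be isomorphic ports with $W_iF_1\cap W_j=\emptyset$ for $i\neq j$. Identify the sets $\Pi\times W_i$ with one another, and let $\tau(c)$ permute them as $c$ permutes $I$, fixing everything else. Then $\tau(C)$ commutes with the action of $S$, and its support is disjoint from that of $\tau(C)^f$ for $f\in F$. So multiplying the action of each $c\in C$ by $\tau(c)$ gives a new bundle. A port $W$ with $WF_1$ disjoint from all the $W_i$ is unaffected.

When pasting we shall name only some of the ports. The remaining places in $I$ are \emph{filled} by adjoining new copies of a specified bundle.

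\subsection{Alternating bundles}
Call a subset of $P$ \emph{thin} if it is a finite union of cosets of subgroups of infinite index in $A$. A thin set contains no coset of a subgroup of finite index. Since $3h(H)<h(P)$, the symmetric set
\[
\mathcal E=HF_1HF_1H
\]
is thin. The condition $H\cap H^q=1$ depends only on the coset $qA$, so it holds for some $q\notin\mathcal E$. Fix such a $q$.

Next choose elements $r_1=1,r_2,\dots,r_d,u,v$ of $P$ such that the $r_i$ generate $P$, $vq\notin H$, and $x^{-1}y\notin\mathcal E$ for any two distinct entries $x,y$ of the list. To do so, choose them successively, taking each $r_j$ outside the subgroup generated by its predecessors. This is possible because a proper subgroup lies in a proper subgroup of finite index. The process stops because $P$ has ACC on subgroups.

By profinite closedness, there is a lattice $D\subseteq A$ such that $q$ and all these elements $x^{-1}y$ lie outside $\mathcal ED$, and
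\begin{equation}\label{deep}
F\cap HD=\emptyset,\qquad vq\notin HD,\qquad (H\setminus A)H^q\cap D=\emptyset .
\end{equation}
In any bundle, if $P_z\subseteq D$ and $C$ is idle on $zHF_1$, then $zH$ is a port. Its isomorphism type is determined by $H_z$ and the restriction of $\alpha(z,-)$ to $H_z$.

Fix $T\subseteq D$ such that the product $(H\cap D)\times(H^q\cap D)\times T$ is direct and has finite index in $D$. For $N$ of finite index in $H\cap D$, put $P(N)=N\times(H^q\cap D)\times T$. We need three bundles, on each of which $C$ is idle:
\begin{itemize}
\item $O=D\backslash P$, with $\alpha=1$. We name its points by elements of $P$.
\item $O'=P(H\cap D)\backslash P$, with base point $o$ and $\alpha=1$.
\item $O_N=P(N)\backslash P$, with base point $o$, where $\alpha$ is induced from the projection $P(N)\to N\subseteq\Pi$.
\end{itemize}
In $O_N$, the point $o$ has stabiliser $N$ in $H$, on which $\alpha$ is the inclusion. The point $oq^{-1}$ has stabiliser $H\cap D$ in $H$, on which $\alpha$ is trivial. Hence the port $oq^{-1}H$ of $O_N$ is isomorphic to every port $xH$ of $O$. So are the ports $oH$ and $oq^{-1}H$ of $O'$. Moreover,
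\begin{equation}\label{onepoint}
oH\cap oH^q=\{o\}\quad\text{in }O'.
\end{equation}
For suppose that $oa=ob$ with $a\in H$ and $b\in H^q$. Then $ab^{-1}\in P(H\cap D)\subseteq D$, so $a,b\in A$ by \eqref{deep}. The product of $H\cap A$, $H^q\cap A$ and $T$ is direct, so $a\in H\cap D$ and $oa=o$.

\begin{proposition}\label{gadget}
Let $\epsilon>0$. Let $z$ be a point of a bundle $Z'$ such that $P_z\subseteq D$, the group $C$ is idle on $zHF_1$, and $H_z$ is displayed at $z$. By adjoining copies of $O$, $O'$ and $O_{H_z}$, and pasting only at $zH$ and at ports outside $Z'$, one can obtain a bundle in which the orbit $Z$ of $z$ has the following properties.
\begin{enumerate}
\item[(i)] $\Pi$ acts on $Z$ as $\Alt(Z)$, and $|Z|\geq5$.
\item[(ii)] $\beta_Z$ is full for every homomorphism $\beta:\Pi\to B$.
\item[(iii)] There is an $S$-invariant set $Z_0\subseteq Z$ with $|Z_0|\leq\epsilon|Z|$, such that $\alpha(x,s)=1$ for all $x\in Z\setminus Z_0$ and $s\in S$.
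\item[(iv)] There is a point $x_0$ fixed by $C$, with $P_{x_0}=D$, $x_0P\subseteq Z_0$ and $x_0SFS\subseteq x_0P\setminus\{x_0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N=H_z$ and start from $Z'\sqcup O_N\sqcup O\sqcup O'$. Ports written as $xH$ are identified by matching their base points $x$. Using any sufficiently large finite transitive $C$-sets, paste
\begin{enumerate}
\item[(1)] $zH\subseteq Z'$ and $oH\subseteq O_N$;
\item[(2)] $oq^{-1}H\subseteq O_N$ and $uH\subseteq O$;
\item[(3)] $r_1H,\dots,r_dH\subseteq O$.
\end{enumerate}
In (1) we fill with copies of $O_N$ at the port $oH$. In every other pasting we fill with copies of $O$ at the port $H$.

Choose $1\neq a\in A_C$ acting trivially on the resulting finite set. Choose distinct primes $\ell_1,\ell_2$ with $a\notin A_C^{\ell_i}$, and put $c_1=a^{\ell_2}$ and $c_2=a^{\ell_1}$. Make two more pastings:
\begin{enumerate}
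\item[(4)] with $I=C/A_C^{\ell_1}$, putting $oq^{-1}H\subseteq O'$ in place $1$ and $vH\subseteq O$ in place $c_1$;
\item[(5)] with $I=C/A_C^{\ell_2}$, putting $oH\subseteq O'$ in place $1$.
\end{enumerate}
All five pastings are permitted by the choice of $D$, and all the adjoined bundles lie in $Z$. The pastings (3), (4) and (5) introduce no nontrivial values of $\alpha$.

(i) The support of $c_1$ in $Z$ is the union of the ports in (4), and that of $c_2$ is the union of the ports in (5). By \eqref{onepoint}, the supports of $c_1^q$ and $c_2$ meet only in $o\in O'$. So $[c_1^q,c_2]$ acts as a $3$-cycle on $\{o,oc_1^q,oc_2\}$. Here $oc_1^q=vq\in O$, while $oc_2$ is the point $1$ of a copy $O_2$ of $O$ used to fill (5).

Let $\approx$ be the equivalence relation on $Z$ generated by the supports of the $3$-cycles in the image of $\Pi$. It is $\Pi$-invariant, and the image contains the alternating group of each class. Translating by $(vq)^{-1}$ shows that $1\in O$ is equivalent to $x=(vq)^{-1}\in O_2$. By \eqref{deep}, $x$ is not in the port of $O_2$, so $C$ fixes $x$.

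The class of $x$ is therefore $C$-invariant. By (3), it contains each $r_i\in O$. It is thus invariant under each $r_i$, and so under $\Pi$. Hence it equals $Z$. As $\Pi$ is perfect, (i) follows.

(ii) Suppose that $\theta$ maps $\beta_Z(\Pi)$ onto a nonabelian simple group and kills $C$. Since $C$ acts nontrivially on $Z$, part (i) shows that $\theta$ does not factor through $\Alt(Z)$. So $\theta$ is surjective on $B_0=\beta_Z(\Pi)\cap B^Z$. By Lemma~\ref{goursat}(i), it kills the kernel $B_1$ of some coordinate map $B_0\to B$. By transitivity we may take the coordinate to be $1\in O$.

By (3), for each $i$ there is $c\in C$ such that $g=r_ic$ fixes $1\in O$ and $\alpha(1,g)=1$. Then $[\beta_Z(g),B_0]\subseteq B_1$, so the image of $g$ under $\theta\beta_Z$ is central and hence trivial. Thus $\theta\beta_Z$ kills every $r_i$, and so kills $\Pi$. This is a contradiction.

(iii) Let $Z_1$ be the union of $oHF_1H\subseteq O'$ with the copies of $O$ used to fill (5). It is $H$-invariant. Since $q\notin\mathcal ED$, the only pasted ports meeting $Z_1F_1$ are those of (5), and their translates by $F_1$ lie in $Z_1$. Hence $C$ and each $C^f$ preserve $Z_1$, and $\alpha=1$ on $Z_1\times S$. Put $Z_0=Z\setminus Z_1$. For fixed $\ell_1$, its size is bounded independently of $\ell_2$, so it suffices to take $\ell_2$ large.

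(iv) Let $x_0$ be the point $q$ in a copy of $O$ used to fill (4). The set $x_0HF_1HF_1$ misses the port of that copy. So $C$ fixes $x_0$, and $x_0SFS=x_0HFH$. This set does not contain $x_0$, by \eqref{deep}.
\end{proof}

\section{Passing to a new wreath product}\label{top}

We now combine the results of \S\ref{tf} and \S\ref{bundles}.

\begin{theorem}\label{core}
Let $P$ be a perfect Bieberbach group with a $4$-small subgroup $H$. Let $\Pi=\Pi(P,H,F)$ and $n\geq4$. There is a full epimorphism $\pi$ from $\Pi$ onto a Bieberbach group $\widetilde P$ such that
\begin{enumerate}
\item[(i)] $\pi(S)$ is $n$-small and $\pi(S)\cap\pi(F)=\emptyset$;
\item[(ii)] $\pi$ is injective on $P$ and on $C$;
\item[(iii)] $\pi|_S$ dominates the restriction to $S$ of the retraction $\Pi\to P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Keep the notation of \S\ref{bundles}.

\emph{Step 1: clean subgroups.} Let $Z'$ be the tautological $P$-bundle on $D\backslash P$, with $C$ idle. Apply Proposition~\ref{gadget} with $\epsilon=1/4$ to obtain $Z$, $Z_0$ and $x_0$. All stabilisers in $P$ of points of $Z$ lie in $D$. So $|Z|$ is a proper multiple of $|P:D|$ and is not prime.

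Let $\sigma\in\Alt(Z)$ have order $1$ or a prime. Either $\sigma$ has a fixed point, or its cycles have length at most $|Z|/2$. In both cases we can conjugate $\sigma$ in $\Alt(Z)$ so that $x_0\langle\sigma\rangle\cap Z_0=\{x_0\}$. Let $\mathcal G$ be the set of preimages in $\Pi$ of the resulting groups $\langle\sigma\rangle$.

An element of $\Gamma\in\mathcal G$ that sends $x_0$ into $Z_0$ must fix $x_0$. So $\Gamma$ is clean, by Proposition~\ref{gadget}(iv). Suppose that $p\in P$ fixes the coset $\Gamma c$, where $c\in C$. Then $cpc^{-1}\in\Gamma$ sends $x_0$ into $Z_0$, so $x_0p=x_0$. Thus
\begin{equation}\label{stab}
P_{\Gamma c}\subseteq D\qquad\text{for all }\Gamma\in\mathcal G\text{ and }c\in C.
\end{equation}

\emph{Step 2: displaying the pieces.} Fix $\Gamma\in\mathcal G$, let $X$ and $w$ be as in Definition~\ref{pieces}, and let $x=\Gamma c$. Let $\overline Y=HD\backslash P$, with base point $y$ and with $C$ acting trivially. Cut the tautological bundle on $X\times\overline Y$ so that $C$ is idle outside $X\times yF_1H$, and call the result $X_1$. Cut it again along $X\times\{y\}$ to obtain $X_2$. Since $q\notin\mathcal ED$,
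\begin{equation}\label{far}
yqHF_1\cap yF_1H=\emptyset .
\end{equation}
By \eqref{stab} and \eqref{far}, the point $z=(x,y)q$ satisfies the hypotheses of Proposition~\ref{gadget} in both $X_1$ and $X_2$.

In $X_1$, the group $S$ acts tautologically on $X\times\{y\}$. By \eqref{far}, this is unaffected by pasting at $zH$. Apply Proposition~\ref{gadget} to $X_1$, for one choice of $\Gamma$ and $x$, with $\epsilon=1/(2n)$. We obtain a bundle $Z_*$ and a point $z_*=(x,y)$ at which both $S$ and $P$ are displayed, with $z_*S\cap z_*F=\emptyset$.

Next, cut the tautological bundle on $X$ along $w$. The result displays $K(x)$ at $x$, and continues to do so however the action of $C$ on $w$ is changed. The set $xL$ is a port in it, isomorphic to the port $xL\times\{y\}$ of $X_2$. Paste these two ports, filling with copies of $X_2$. By \eqref{far} we may still apply Proposition~\ref{gadget} at $z\in X_2$. The resulting bundle contains $x$ and displays $K(x)$ there.

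We now have finitely many bundles $Z^1,\dots,Z^r$, among them $Z$ and $Z_*$, each satisfying Proposition~\ref{gadget}(ii). Every piece of every $\Gamma\in\mathcal G$ is displayed by one of them.

\emph{Step 3: removing torsion.} By Corollary~\ref{FP}, there is a map $\beta$ from $\Pi$ onto a Bieberbach group $B$ that dominates the permutation actions on all the $Z^j$. The map $\phi=(\beta_{Z^1},\dots,\beta_{Z^r})$ has abelian-by-finite image, and it is full by Lemma~\ref{goursat}.

Let $K$ be a piece, and suppose that $\phi(g)$ has finite order for some $g\in K$. As $K$ is displayed, $\beta(g)$ has finite order, so $\beta(g)=1$. Then $g$ acts trivially on every $Z^j$. Hence $\phi(g)$ lies in a direct power of $B$, and so is trivial. This verifies hypothesis (b) of Proposition~\ref{unwrap}, and (a) holds by Step 1. By that proposition and Lemma~\ref{goursat}, we obtain a full map $\eta$ from $\Pi$ onto a Bieberbach group, dominating the action on $Z_*$.

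\emph{Step 4: making $S$ small.} The natural map $\lambda:\Pi\to\Lambda(P,HD)$ has Bieberbach image. It is injective on $P$ and on $C$, and it dominates the retraction to $P$. Put
\[
\mu=(\eta,\lambda),\qquad\pi=(\eta,\mu_{Z_*}),\qquad\widetilde P=\pi(\Pi).
\]
Then $\pi$ is full and $\widetilde P$ is abelian-by-finite. An element of finite order in $\widetilde P$ has trivial first component. Its second component then lies in the torsion-free group $\mu(\Pi)^{Z_*}$. So $\widetilde P$ is a Bieberbach group.

Parts (ii) and (iii) hold because $Z_*$ displays $S$ and $P$. Since $z_*S\cap z_*F=\emptyset$, we have $\pi(S)\cap\pi(F)=\emptyset$.

Finally, $\mu_{Z_*}|_S$ dominates $\eta|_S$, so projection to the second component is injective on $\pi(S)$. Let $\widetilde A$ be a lattice of $\widetilde P$ acting trivially on $Z_*$, and let $U\subseteq Z_*$ be the set given by Proposition~\ref{gadget}(iii). Then $\pi(S)\cap\widetilde A$ projects injectively into $\mu(\Pi)^U$. As $|U|\leq|Z_*|/(2n)$ and $\Pi$ acts as $\Alt(Z_*)$, the set $U$ has $n$ pairwise disjoint translates. The corresponding conjugates of $\pi(S)\cap\widetilde A$ generate their direct product.
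\end{proof}

\begin{definition}
A triple $(P,H,H^*)$ is \emph{admissible} if $P$ is a perfect Bieberbach group, $H^*$ is a $4$-small subgroup of $P$, and $H$ is a subgroup of infinite index in $H^*$.
\end{definition}

For an admissible triple, $P$ acts faithfully on $H\backslash P$. An example is $(C,1,\langle a\rangle)$ with $1\neq a\in A_C$. Indeed, $a$ is not central, and $\Alt(5)$ has no nontrivial rational representation of degree less than $4$.

\begin{proposition}\label{step}
Let $(P,H,H^*)$ be admissible, let $F=F^{-1}\subseteq P\setminus H$ be finite, and let $n\geq4$. There are an admissible triple $(\widetilde P,\widetilde H,\widetilde H^*)$, with $\widetilde H^*$ being $n$-small, and a full epimorphism
\[
\psi:\Pi(P,H,F)\to\Lambda(\widetilde P,\widetilde H).
\]
Moreover $\psi$ embeds $P$ in $\widetilde P$, and it maps no nontrivial element of $C$ into the base group.
\end{proposition}

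\begin{proof}
Choose a subgroup $H^+$ of finite index in $H^*$ that contains $H$ and misses $F$. Apply Theorem~\ref{core} to $\Pi^+=\Pi(P,H^+,F)$, obtaining $\pi:\Pi^+\to\widetilde P$. We also write $\pi$ for the induced map on $\Pi=\Pi(P,H,F)$. Let $S\subseteq\Pi$ and $S^+\subseteq\Pi^+$ be the subgroups defined in \S\ref{tf}, and put
\[
\widetilde H=\pi(S),\qquad\widetilde H^*=\pi(S^+).
\]
By Theorem~\ref{core}(iii), the retraction induces a map $\widetilde H^*\to H^+$ sending $\widetilde H$ onto $H$. So distinct cosets $Ht$ with $t\in H^+$ give distinct cosets $\widetilde H\pi(t)$. In particular, the new triple is admissible.

Let $y$ be the base point of $\widetilde H\backslash\widetilde P$, and define
\[
\psi(p)=\pi(p)\quad(p\in P),\qquad\psi(c)=c^{(y)}\pi(c)\quad(c\in C).
\]
The group $\pi(S)$ fixes $y$. So $\psi$ is a homomorphism on $C$ and respects the relations $[H,C]=1$. For $f\in F$, the points $y$ and $y\pi(f)$ are distinct by Theorem~\ref{core}(i), and both are fixed by $\pi(C)$ and by $\pi(C^f)$. So $\psi$ also respects $[C,C^f]=1$.

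For $t\in H^+$ we have $\pi(c^t)=\pi(c)$, and hence
\[
\psi(c^tc^{-1})=c^{(y\pi(t))}\,(c^{(y)})^{-1}.
\]
Choose $t_1,t_2\in H^+$ with $y$, $y\pi(t_1)$, $y\pi(t_2)$ distinct. Commutators of the displayed elements for $t_1$ with those for $t_2$ generate $C^{(y)}$. So the image of $\psi$ contains $C^{(y)}$, $\pi(C)$ and $\pi(P)$, and $\psi$ is onto.

Since $\pi$ is full, the normal closure of $\psi(C)$ maps onto $\widetilde P$. It contains the base group by Lemma~\ref{normal}, so $\psi$ is full. The last assertions follow from Theorem~\ref{core}(ii).
\end{proof}

\section{The group and its group rings}\label{limit}

A \emph{stage} is a group $\Pi(P,H,F)$ together with an admissible triple $(P,H,H^*)$. Every stage is finitely presented. We pass from one stage to a \emph{later} one by composing epimorphisms of two kinds.
\begin{enumerate}
\item[(M1)] Enlarge $F$. In this way any finite set of relations of $\Lambda(P,H)$ can be made to hold.
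\item[(M2)] Lift the map $\psi$ of Proposition~\ref{step} to $\Pi(P,H,F)\to\Pi(\widetilde P,\widetilde H,\widetilde F)$. For large $\widetilde F$ there is a lift that is onto and restricts to the embedding $P\to\widetilde P$, since each of these requirements involves only finitely many relations.
\end{enumerate}

\begin{lemma}\label{force}
Let $\Sigma$ be a finite subset of a stage and let $\epsilon>0$. There is a later stage $\Pi$ in which the set $\Sigma'$ of nontrivial images of elements of $\Sigma$ has the following properties.
\begin{enumerate}
\item[(a)] Each element of $\Sigma'$ normally generates $\Pi$.
\item[(b)] $\omega(\Pi)\subseteq J(\Sigma')$.
\item[(c)] There is a finitely supported probability measure $\nu$ on $\Pi$ with $\|\nu g-\nu\|_1<\epsilon$ for all $g\in\Sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The properties pass to later stages, so we may arrange them in turn.

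(a) We treat one element $g\in\Sigma$ at a time. If $g$ is trivial in $\Lambda(P,H)$, kill it by (M1). Otherwise, by Lemma~\ref{normal} and (M1), we may assume that its normal closure contains some $1\neq c\in C$. Apply (M2). Since $\psi(c)$ is outside the new base group, Lemma~\ref{normal} and (M1) let us assume that the normal closure of $g$ contains the new copy of $C$. Apply (M2) again. As $\psi$ is full, $g$ normally generates the resulting wreath product. After (M1), it normally generates the stage.

(b) Apply (M2) with $n>|\Sigma'|$. By (a), each $g\in\Sigma'$ has a nontrivial image $p$ in $\widetilde P$. The group $\widetilde H^*$ has $n$ conjugates that intersect pairwise trivially, and the infinite cyclic group $\langle p\rangle$ meets at most one of them nontrivially. Hence some conjugate of $\widetilde H$ meets all of these cyclic groups trivially. Proposition~\ref{ring} now gives $\omega(C)\subseteq J(\Sigma')$ in $\Z\Lambda(\widetilde P,\widetilde H)$.

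As $C$ is finitely generated, (M1) lets us assume the same inclusion for the stage. The normal subgroup $\{g:1-g\in J(\Sigma')\}$ then contains $C$. One more application of (M2) and (M1) makes this subgroup the whole group, as in (a).

(c) The group $\Lambda(P,H)$ is amenable. Take a suitable F{\o}lner set in it, and lift that set to the stage. By (M1), we may assume that the finitely many equations $xg=x'$ between its elements, with $g\in\Sigma'$, also hold between the lifts. Let $\nu$ be the uniform measure on the lifts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Pi_0$ be any stage, and write it as an increasing union of finite sets $\Sigma_i$. Applying Lemma~\ref{force} to the image of $\Sigma_i$ with $\epsilon=1/i$, for $i=1,2,\dots$, gives epimorphisms
\[
\Pi_0\to\Pi_1\to\Pi_2\to\cdots,\qquad\Pi_i=\Pi(P_i,H_i,F^{(i)}).
\]
Let $G$ be the direct limit, which is finitely generated. These maps restrict to embeddings $P_i\to P_{i+1}$, so $G$ contains every $P_i$ and is infinite.

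(i) A finite set $\Sigma\subseteq G\setminus\{1\}$ lies in the image of some $\Sigma_i$. Since $J(-)$ reverses inclusions, Lemma~\ref{force}(b) gives $\omega(G)\subseteq J(\Sigma)$. Now apply Lemma~\ref{criterion}.

(ii) Suppose that $ab=0$ for nonzero $a,b\in kG$. Lift their supports bijectively to $\Pi_0$. For large $i$, the lifted elements satisfy $ab=0$ in $k\Pi_i$. By Lemma~\ref{force}(a), we may also assume that $x^{-1}x'$ normally generates $\Pi_i$ whenever $x\neq x'$ lie in the same support. The retraction $\Pi_i\to P_i$ is then injective on both supports, so $kP_i$ has zero divisors. But the group algebra of a torsion-free polycyclic-by-finite group over any field is a domain \cite{KLM}. Hence $kG$ is a domain.

Pushing the measures of Lemma~\ref{force}(c) forward to $G$ shows that $G$ satisfies Reiter's condition, so $G$ is amenable. By Tamari's theorem, a group algebra of an amenable group that is a domain is an Ore domain; see \cite[Theorem~A.1]{BK}.
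\end{proof}

\begin{proof}[Proof of Corollary~\ref{DME}]
The prime ideals of $kG$ are $0$ and the augmentation ideal $\mathfrak g$. Both are locally closed, and $\mathfrak g$ is primitive and rational.

Let $1\neq g\in G$. Then $g$ has infinite order, so $1-g+g^2$ is not a unit of $k\langle g\rangle$, and hence not a unit of $kG$. This element is congruent to $1$ modulo $\mathfrak g$, so $\mathfrak g$ is not in the Jacobson radical. Some simple module is therefore not killed by $\mathfrak g$. That module is faithful, so $0$ is primitive.

By Theorem~\ref{main}(i), $G$ is an infinite simple group. As it is finitely generated, it has no nontrivial finite conjugacy class. By Formanek's theorem \cite[Theorem~4.5.8]{P}, the quotient division ring of $kG$ then has centre $k$. So $0$ is rational, and the DME holds. Finally, an infinite simple group is not polycyclic-by-finite, and $\GKdim kG=\infty$ by Gromov's theorem \cite{G}.
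\end{proof}

\begin{remarks}\label{final}
(i) The algebra $kG$ is not noetherian. In Lemma~\ref{force}(b) we used $n$-small subgroups with $n$ unbounded, so $h(P_i)\to\infty$. The chain $P_0\subseteq P_1\subseteq\cdots$ therefore does not terminate. The augmentation ideals of its terms generate a non-terminating chain of right ideals of $kG$.

(ii) The group $G$ is simple, torsion-free and amenable. It is not elementary amenable, because an infinite finitely generated elementary amenable group is never simple \cite{Ch}. So $G$ has all the group-theoretic properties listed for a minimal counterexample in \cite[Theorem~1.6]{BBS}, except for ACC on subgroups. We do not know whether an amenable group with ACC on subgroups must be polycyclic-by-finite.
\end{remarks}

\end{document}
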